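# Vertical projections in the Heisenberg group do not decrease dimension: an elementary proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harris proved that if a Borel set $A$ in the first Heisenberg group has Hausdorff dimension $2<\dim A<3$, then almost every vertical projection of $A$ has packing dimension at least $\dim A$. His proof uses variable coefficient local smoothing and a Kakeya-type projection estimate. We give a short, self-contained proof that uses neither. It yields the same lower bound for the Hausdorff dimension of the projections. This settles the remaining range of a conjecture of Balogh, Durand-Cartagena, Fässler, Mattila and Tyson.

## 1. Introduction

The Heisenberg group is $\mathbb H=\mathbb C\times\mathbb R$ with the product
$$(z,t)*(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad \omega(z,z')=\operatorname{Im}(\bar z z').$$
The Korányi metric is $d_{\mathbb H}(p,q)=\|q^{-1}*p\|_{\mathbb H}$, where $\|(z,t)\|_{\mathbb H}=(|z|^4+16t^2)^{1/4}$. Balls $B(p,r)$, Hausdorff dimension $\dim$ and packing dimension $\dim_P$ refer to this metric.

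For $p=(z_p,t_p)$, define real functions $u_p,v_p,f_p$ of $\theta$ by
$$z_pe^{-i\theta}=u_p+iv_p,\qquad f_p=t_p+\tfrac12u_pv_p=t_p+\tfrac14\operatorname{Im}\big(z_p^2e^{-2i\theta}\big).$$
The vertical projection onto the plane $\mathbb V_\theta^\perp=ie^{i\theta}\mathbb R\times\mathbb R$ is $P_\theta(p)=(ie^{i\theta}v_p(\theta),f_p(\theta))$. Thus
$$d_{\mathbb H}(P_\theta p,P_\theta q)^4=|v_p(\theta)-v_q(\theta)|^4+16\,|f_p(\theta)-f_q(\theta)|^2. \tag{1}$$

### Previous results

Balogh, Durand-Cartagena, Fässler, Mattila and Tyson [1, Conjecture 1.5] conjectured that every Borel set $A\subset\mathbb H$ satisfies
$$\dim P_\theta(A)\ge\min\{\dim A,3\}\quad\text{for a.e. }\theta\in[0,\pi),$$
and proved this for $\dim A\le1$. Fässler and Orponen [3] proved it for $\dim A\le 2$ and for $\dim A\ge3$. For $2<\dim A<3$ they obtained the lower bound $\max\{2,2\dim A-3\}$.

In this remaining range, Harris [8, Theorem 1.1] proved that $\dim_PP_\theta(A)\ge\dim A$ for a.e. $\theta$. For Hausdorff dimension he obtained a bound slightly above $1+\frac12\dim A$, which improves on [3] when $\dim A<(17+\sqrt{33})/8$. His proofs rest on the local smoothing theorem of Gao, Liu, Miao and Xi [5], and on an $L^{3/2}$ projection estimate [7] derived from the trilinear Kakeya inequality. I know of no other proof of his packing dimension theorem, and of no better Hausdorff dimension bound.

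### The result

**Theorem 1.** *Let $A\subset\mathbb H$ be a Borel set with $\dim A>2$. Then, for a.e. $\theta\in[0,\pi)$,*
$$\dim_PP_\theta(A)\ \ge\ \dim P_\theta(A)\ \ge\ \min\{\dim A,3\}.$$

The first inequality holds for every set, so we prove the second. Theorem 1 contains Theorems 1.1 and 1.2 of [8]. Together with the known case $\dim A\le2$, it proves the conjecture.

Apart from Plancherel's theorem and basic measure theory, the proof quotes only two standard facts.

* **Frostman's lemma** [9]. If $A\subset \mathbb H$ is Borel and $0<s<\dim A$, then there is a Borel probability measure $\mu$, with compact support in $A$, such that
$$\mu(B(p,r))\lesssim r^s\qquad(p\in\mathbb H,\ r>0).\tag{2}$$
* **The mass distribution principle.** If a Borel probability measure on a compact metric space $X$ has lower local dimension at least $s$ almost everywhere, then $\dim X\ge s$.

### Method and credits

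We bound the mass of the points $q$ whose projection lies within $\delta$ of $P_\theta p$. If the Euclidean distance from $q$ to $p$ is much larger than $\delta$, then $f_p-f_q$ has a large derivative at $\theta$, and a first moment bound suffices. For the remaining $q$ we use only the functions $f_q$ and an upper bound on the mass of Euclidean balls. Neither part needs the lower density condition that restricts the argument of [8] to packing dimension.

The functions $f_p$ were used for this problem in [3], and localisation to Euclidean $\delta$-balls appears in [8]. The far points are counted with the classical $L^2$ estimate for Radon transforms and a high–low splitting in the spirit of [6].

The estimate for the near points is a local form of the restricted projection theorem of Käenmäki, Orponen and Venieri [10]. The proofs of that theorem known to me use curve tangency estimates [10, 13] or decoupling [4]. We prove what we need from scratch, using Kaufman's averaging argument [11] and a pointwise form of the submodularity of entropy. Encoding a measure by a Lipschitz function of the scales is familiar from [12], and submodularity for box partitions is used in [2]. The new ingredients are the near–far splitting and the telescoping argument in Lemma 4.

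We write $X\lesssim Y$ for $X\le CY$, where $C$ does not depend on the scales or the variable points. We write $X\approx Y$ if $X\lesssim Y\lesssim X$.

## 2. Reduction to two estimates

Let $\mathcal T=\operatorname{span}\{1,\cos2\theta,\sin2\theta\}$, with the supremum norm $\|\cdot\|$. This space contains every $f_p$ and is invariant under translation and differentiation. For $g\in\mathcal T$ and $\rho,\sigma>0$,
$$\|g\|\approx |g(\theta)|+|g'(\theta)|+|g''(\theta)|\quad\text{uniformly in }\theta, \tag{3}$$
$$\big|\{\theta\in[0,\pi]:|g(\theta)|\le\rho,\ |g'(\theta)|\ge\sigma\}\big|\le 6\rho/\sigma. \tag{4}$$
For (3), check $\theta=0$ and translate. For (4), change variables on each of the at most three intervals of monotonicity of $g$.

We use the following form of the Borel–Cantelli lemma. It holds because $\sum n^{-2}X_n$ is integrable.

**(BC)** *If $X_n\ge0$ and $\sup_n\int X_n<\infty$, then almost everywhere $X_n\le n^2$ for all large $n$.*

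Throughout, $\delta=2^{-n}$ and $o(1)$ refers to $n\to\infty$. In particular $n^2=\delta^{-o(1)}$. Denote the last coordinate of $q^{-1}*p$ by
$$\tau(p,q)=t_p-t_q+\tfrac12\omega(z_p,z_q).$$
The cylinder $\{|z|\le r,\ |t|\le w\}$ is covered by $O(1+w/r^2)$ balls of radius $2r$ centred on the $t$-axis. By left invariance, (2) therefore implies
$$\mu\{q:|z_p-z_q|\le r,\ |\tau(p,q)|\le w\}\lesssim r^s+wr^{s-2}. \tag{5}$$

The following two estimates are proved in Sections 3–5.

**Lemma 2.** *Let $2<s<3$, and let $\mu$ be a compactly supported probability measure satisfying (2). Then for all $r,w>0$,*
$$N(r,w):=(\mu\times\mu)\{(p,q):|z_p-z_q|\le r,\ |\tau(p,q)|\le w\}\lesssim wr^{s-2}+w^{s-2}r^{4-s}.$$

**Proposition 3.** *Let $\alpha\ge1$, and let $\nu$ be a Borel probability measure on $\mathcal T$ that gives mass $\lesssim r^\alpha$ to every ball of radius $r$. Then for $\nu\times d\theta$-a.e. $(f,\theta)$ and every $C\ge1$,*
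$$\nu\{g:\|g-f\|\le C\delta,\ |g(\theta)-f(\theta)|\le\delta^2\}\le\delta^{\alpha+1-o(1)}.$$

### Proof of Theorem 1

Fix $2<s<\min\{\dim A,3\}$ and take $\mu$ from Frostman's lemma.

**Localisation.** Taking $p=0$ and $r\to0$ in (5) shows that the $t$-axis is $\mu$-null. Choose $p_0\in\operatorname{supp}\mu$ off this axis. For $0<\kappa<|z_{p_0}|/2$, put
$$\Theta=\{\theta\in[0,\pi):|u_{p_0}(\theta)|\ge2\kappa\}.$$
As $\kappa\to0$, these sets exhaust all but one point of $[0,\pi)$. It suffices to prove $\dim P_\theta(A)\ge s$ for a.e. $\theta\in\Theta$, since we can then let $\kappa\to0$ and $s\to\min\{\dim A,3\}$ along sequences. Constants may now depend on $\kappa$.

Replace $\mu$ by its normalised restriction to the closed Euclidean ball $U$ of radius $\kappa$ about $p_0$. For $p,q\in U$ we have $|z_p+z_q|\ge2\kappa$, so
$$\|f_p-f_q\|=|t_p-t_q|+\tfrac14|z_p^2-z_q^2|\approx|p-q|,$$
where $|p-q|$ is the Euclidean distance. Also $|\tau(p,q)|\lesssim|p-q|$. By (5) with $w\approx r$, Euclidean balls of radius $r$ have mass $\lesssim r^{s-1}$. Hence the image $\nu$ of $\mu$ under $p\mapsto f_p$ satisfies the hypothesis of Proposition 3 with $\alpha=s-1$.

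By (1), every $q\in U$ with $P_\theta q\in B(P_\theta p,\delta)$ lies in
$$T(p,\theta)=\{q\in U:|v_p(\theta)-v_q(\theta)|\le\delta,\ |f_p(\theta)-f_q(\theta)|\le\delta^2\}.$$
Let $L$ be a large constant. Split this set into $T_{\rm near}$, where $|z_p-z_q|\le L\delta$, and the remainder $T_{\rm far}$.

**Near points.** If $q\in T_{\rm near}(p,\theta)$, the definition of $f_p$ gives $|t_p-t_q|\lesssim\delta$, and so $\|f_p-f_q\|\lesssim\delta$. Proposition 3 yields
$$\mu(T_{\rm near}(p,\theta))\le\delta^{s-o(1)}\quad\text{for a.e. }(p,\theta).$$

**Far points.** Put $g=f_p-f_q$, $\Delta u=u_p-u_q$ and $\bar u=(u_p+u_q)/2$, and define $\Delta v,\bar v$ in the same way. Since $\omega(z_p,z_q)=u_pv_q-v_pu_q$, $u_p'=v_p$ and $v_p'=-u_p$, we have
$$g=\tau(p,q)+\bar u\,\Delta v,\qquad g'=\bar v\,\Delta v-\bar u\,\Delta u. \tag{6}$$
Suppose that $\theta\in\Theta$ and $q\in T_{\rm far}(p,\theta)$. At this $\theta$,
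$$\kappa\le|\bar u|\lesssim1,\qquad|\bar v|\lesssim1,\qquad|\Delta v|\le\delta,\qquad|\Delta u|\ge|z_p-z_q|-\delta.$$
If $L$ is large enough, (6) gives
$$|\tau(p,q)|\le L\delta,\qquad |g'(\theta)|\ge\tfrac\kappa2|z_p-z_q|.$$
Also $|g(\theta)|\le\delta^2$. By (4), for a fixed pair $(p,q)$ the set of such $\theta$ has measure $\lesssim\delta^2/|z_p-z_q|$.

Group the pairs according to $r/2<|z_p-z_q|\le r$, with $r$ dyadic and $\delta\le r\lesssim1$. Fubini's theorem and Lemma 2 give
$$\int_\Theta\!\int\mu(T_{\rm far}(p,\theta))\,d\mu(p)\,d\theta
\lesssim\sum_r\frac{\delta^2}{r}N(r,L\delta)
\lesssim\sum_r\big(\delta^3r^{s-3}+\delta^sr^{3-s}\big)\lesssim\delta^s .$$
By (BC), $\mu(T_{\rm far}(p,\theta))\le\delta^{s-o(1)}$ for a.e. $(p,\theta)\in U\times\Theta$.

**Conclusion.** Add the two bounds. For a.e. $\theta\in\Theta$, the image of $\mu$ under $P_\theta$ has lower local dimension at least $s$ almost everywhere. It is carried by the compact set $P_\theta(\operatorname{supp}\mu)\subset P_\theta(A)$. Hence $\dim P_\theta(A)\ge s$. ∎

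## 3. Proof of Lemma 2

Put $M(\varepsilon)=\sup_{r>0}r^{-s}N(r,\varepsilon r^2)$. By (5), $M(\varepsilon)\lesssim1+\varepsilon$, which proves the lemma when $w\ge r^2$. It remains to show that $M(\varepsilon)\lesssim\varepsilon^{s-2}$ for $\varepsilon\le1$. We claim that
$$M(\varepsilon)\le 6^sK^{-1}M(K\varepsilon)+CK\varepsilon^{s-2}\qquad(0<\varepsilon\le1\le K). \tag{7}$$
Assume this, and use $s<3$ to fix $K$ with $6^sK^{s-3}\le\frac12$. The function $m(\varepsilon)=\varepsilon^{2-s}M(\varepsilon)$ is bounded on $[1,K]$ and satisfies $m(\varepsilon)\le\frac12m(K\varepsilon)+CK$ on $(0,1]$. By iteration it is bounded on $(0,1]$, as required.

To prove (7), fix $r$ and set $\rho=\varepsilon r\le r$ and $w=\varepsilon r^2=\rho r$.

**Smoothing.** Choose $p$ according to $\mu$, and then $p'$ uniformly in $B(p,\rho)$. These balls all have the same Lebesgue measure $c\rho^4$, so $p'$ has density $h(p')=\mu(B(p',\rho))/(c\rho^4)$. By (2),
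$$\|h\|_2^2\le\|h\|_\infty\lesssim\rho^{s-4}.$$
Let $(q,q')$ be an independent copy of $(p,p')$. Write $p'=p*(\zeta_1,\sigma_1)$ and $q'=q*(\zeta_2,\sigma_2)$, where $|\zeta_j|\le\rho$ and $|\sigma_j|\le\rho^2/4$. Passing from $(p,q)$ to $(p',q')$ changes $z_p-z_q$ by at most $2\rho$. It changes $\tau$ by
$$\big|\sigma_1-\sigma_2+\tfrac12\omega(z_p-z_q,\zeta_1+\zeta_2)+\tfrac12\omega(\zeta_1,\zeta_2)\big|\le\rho|z_p-z_q|+\rho^2 .$$
So a pair counted by $N(r,w)$ has $|z_{p'}-z_{q'}|\le3r$ and $|\tau(p',q')|\le3w$. Conversely, if $|z_{p'}-z_{q'}|\le4r$ and $|\tau(p',q')|\le3Kw$, then $(p,q)$ is counted by $N(6r,36Kw)$.

Fix a smooth function $\chi$ on $\mathbb C$ with $1_{\{|z|\le3\}}\le\chi\le1_{\{|z|\le4\}}$, and let
$$\phi=1_{[-3w,3w]}-K^{-1}1_{[-3Kw,3Kw]},\qquad I=\iint\chi\Big(\frac{z_p-z_q}r\Big)\phi(\tau(p,q))\,h(p)h(q)\,dp\,dq .$$
The two implications above give
$$N(r,w)\le I+K^{-1}N(6r,36Kw)\le I+K^{-1}(6r)^sM(K\varepsilon). \tag{8}$$

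**The $L^2$ bound.** Since $\int\phi=0$,
$$|\hat\phi(\lambda)|\le2\pi|\lambda|\int|t\phi(t)|\,dt\lesssim Kw^2|\lambda|.$$
For a bounded, compactly supported $k:\mathbb H\to\mathbb C$, put $k_\lambda(z)=\int e^{2\pi i\lambda t}k(z,t)\,dt$. Plancherel's theorem in $t$ gives
$$\iint\phi(\tau(p,q))k(p)\overline{k(q)}\,dp\,dq=\int\hat\phi(\lambda)\iint e^{\pi i\lambda\omega(z,z')}k_\lambda(z)\overline{k_\lambda(z')}\,dz\,dz'\,d\lambda .$$
The operator with kernel $e^{\pi i\lambda\omega(z,z')}$ is the planar Fourier transform followed by a rotation and a dilation by $\lambda/2$. Its norm on $L^2(\mathbb R^2)$ is therefore $2/|\lambda|$. Hence the last display has absolute value
$$\lesssim Kw^2\int\|k_\lambda\|_2^2\,d\lambda=Kw^2\|k\|_2^2.$$

Now write $\chi(z/r)=\int\hat\chi(\xi)e^{2\pi i\xi\cdot z/r}d\xi$, and apply this bound to $k(p)=e^{2\pi i\xi\cdot z_p/r}h(p)$ for each $\xi$. Since $\hat\chi\in L^1$,
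$$|I|\lesssim Kw^2\|h\|_2^2\lesssim Kw^2\rho^{s-4}=K\varepsilon^{s-2}r^s .$$
Together with (8), this proves (7). ∎

## 4. Proof of Proposition 3

For $x,y\in[0,\infty)^3$, let $x\vee y$ and $x\wedge y$ be the coordinatewise maximum and minimum. The relation $x\le y$ is also coordinatewise, and $|x|_1$ is the $\ell^1$ norm. Coordinates are indexed by $0,1,2$, with standard basis $e_0,e_1,e_2$. Call $x$ a *progression* if $x=(c+2h,c+h,c)$ with $c,h\ge0$.

We deduce the proposition from the following lemma, which is proved in Section 5.

**Lemma 4.** *Let $\alpha\ge1$. Suppose that $G:[0,\infty)^3\to\mathbb R$ satisfies:*

* **(G1)** *$0\le G(y)-G(x)\le|y-x|_1$ whenever $x\le y$.*
* **(G2)** *$G(x\vee y)+G(x\wedge y)\le G(x)+G(y)$ for all $x,y$.*
* **(G3)** *For every progression $x$, every $j\in\{0,1\}$ and all $l,d\ge0$,*
$$G(x+le_j)\ge\min\{G(x+le_j+de_{j+1}),\ G(x)+l-d\}.$$
* **(G4)** *$G(a,a,a)\ge\alpha a$ for all $a\ge 0$.*

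*Then $G(2,1,1)\ge\alpha+1$.*

The function $G$ will record the masses of the boxes $f+R_x(\theta)$, where
$$R_x(\theta)=\{g\in\mathcal T:|g^{(j)}(\theta)|\le\delta^{x_j}\text{ for }j=0,1,2\}.$$
For fixed $\theta$ and $n$, partition $\mathcal T$ into *$x$-cells* according to the half-open dyadic intervals of length $2^{-\lceil nx_j\rceil}$ that contain $g^{(j)}(\theta)$, for $j=0,1,2$. Let $m_x=m_x(f,\theta,n)$ be the $\nu$-mass of the $x$-cell containing $f$. Then $0<m_x\le\nu(f+R_x(\theta))$ for a.e. $(f,\theta)$. Write $\mathbb E$ for integration against $d\nu(f)\,d\theta/\pi$.

### Three first moment bounds

**(a)** *If $x\le y$ and $C\ge1$, then*
$$\mathbb E\,\frac{\nu(f+CR_x(\theta))}{m_y}\lesssim_C\delta^{-|y-x|_1}.$$

For fixed $\theta$, the integral in $f$ is at most $\sum_Q\nu(Q+CR_x(\theta))$, summed over the $y$-cells $Q$. Each point of $\mathcal T$ lies in $O_C(\delta^{-|y-x|_1})$ of these sets. This proves (a).

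**(b)** *For all $x,y$,*
$$\mathbb E\,\frac{m_x\,m_y}{m_{x\vee y}\,m_{x\wedge y}}\le1.$$

Each $(x\vee y)$-cell is the intersection of an $x$-cell $Q$ and a $y$-cell $Q'$, both contained in one $(x\wedge y)$-cell $W$. So the integral in $f$ is at most
$$\sum_{W:\,\nu(W)>0}\ \sum_{Q,Q'\subset W}\frac{\nu(Q)\nu(Q')}{\nu(W)}=\sum_W\nu(W)=1.$$

**(c)** *Let $x,j,l,d$ be as in (G3), and put $S(\theta)=R_{x+le_j}(\theta)\setminus R_{x+le_j+de_{j+1}}(\theta)$. For an absolute constant $C_0\in\mathbb N$,*
$$\mathbb E\,\frac{\nu(f+S(\theta))}{\nu(f+C_0R_x(\theta))}\lesssim\delta^{l-d}.$$

Write $x=(c+2h,c+h,c)$. Divide $[0,\pi]$ into $O(\delta^{-h})$ closed intervals $J$ of length at most $\delta^h$, and put $V_J=\bigcup_{\theta\in J}R_x(\theta)$. If $g\in V_J$, then $|g''|\lesssim\delta^c$ everywhere, by (3). Integrating twice gives $|g'|\lesssim\delta^{c+h}$ and $|g|\lesssim\delta^{c+2h}$ throughout $J$. Hence, for a suitable $C_0$,
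$$S(\theta)\subset V_J\subset C_0R_x(\theta)\qquad(\theta\in J).$$
If $g\in S(\theta)$, then $|g^{(j)}(\theta)|\le\delta^{x_j+l}$ and $|g^{(j+1)}(\theta)|>\delta^{x_{j+1}+d}$. For fixed $g$, this happens on a set of $\theta$ of measure at most $6\delta^{h+l-d}$, by (4) applied to $g^{(j)}$. For $f\in\operatorname{supp}\nu$, Fubini's theorem now gives
$$\int_J\frac{\nu(f+S(\theta))}{\nu(f+C_0R_x(\theta))}\,d\theta\le\frac1{\nu(f+V_J)}\int_J\nu(f+S(\theta))\,d\theta\le6\delta^{h+l-d}.$$
Summing over $J$ proves (c).

### Passing to the limit

Apply (BC) to (a), (b) and (c), for all rational $x,y,l,d$ and all $C\in\mathbb N$. These are countably many conditions. So for a.e. $(f,\theta)$, each of these ratios is eventually at most $n^2$ times its stated bound. Fix such a pair $(f,\theta)$, with $m_x>0$ for all rational $x$ and all $n$.

Suppose that the proposition fails at $(f,\theta)$. By (3), there are $C\in\mathbb N$ and $\eta>0$ such that, along a sequence of $n$,
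$$\nu(f+CR_{(2,1,1)}(\theta))\ge\delta^{\alpha+1-\eta}. \tag{9}$$
For rational $x\le y$ and large $n$, (a) gives
$$m_y\le m_x\le n^2\delta^{-|y-x|_1}m_y. \tag{10}$$
Since $m_{(0,0,0)}$ does not depend on $n$, each sequence $\log m_x/\log\delta$ is bounded. Pass to a diagonal subsequence along which
$$G(x)=\lim\frac{\log m_x}{\log\delta}$$
exists for every rational $x$. By (a) with $y=x$, along this subsequence
$$\nu(f+C'R_x(\theta))=\delta^{G(x)+o(1)}\quad\text{for every }C'\in\mathbb N. \tag{11}$$

We check (G1)–(G4) for rational parameters. Property (G1) follows from (10), and (G2) follows from (b). By (c), for large $n$,
$$\nu(f+R_{x+le_j}(\theta))\le\nu(f+R_{x+le_j+de_{j+1}}(\theta))+n^2\delta^{l-d}\,\nu(f+C_0R_x(\theta)).$$
Together with (11), this gives (G3). Finally, $R_{(a,a,a)}(\theta)$ has diameter $\lesssim\delta^a$ by (3), so the hypothesis on $\nu$ gives (G4).

By (G1), $G$ is Lipschitz. It therefore extends continuously to $[0,\infty)^3$, and (G1)–(G4) persist. Lemma 4 gives $G(2,1,1)\ge\alpha+1$. This contradicts (9) and (11). ∎

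## 5. Proof of Lemma 4

By (G1), $G$ is continuous and nondecreasing in each variable. Put
$$\Phi(a)=G(a,1,1)-(\alpha+a-1),\qquad 1\le a\le2.$$
Then $\Phi(1)\ge0$ by (G4). Suppose for a contradiction that $\Phi(2)=-2\gamma<0$.

For each value in $[-2\gamma,-\gamma]$, take the first point at which $\Phi$ attains that value. These points form an infinite set $Z\subset(1,2]$. Every $a\in Z$ satisfies
$$G(a,1,1)-G(a',1,1)<a-a'\qquad(1\le a'<a), \tag{12}$$
because $\Phi(a)<\Phi(a')$. Since $G(a,a,a)\ge\alpha a\ge\alpha+a-1$, it also satisfies
$$G(a,a,a)-G(a,1,1)\ge\gamma. \tag{13}$$

**Step 1.** *If $a\in Z$ and $1\le c\le b\le(a+c)/2$, then*
$$G(a,b,c)=G(a,c,c). \tag{14}$$

Suppose $c\le b<(a+c)/2$, and put $a'=2b-c\in[1,a)$. Then $(a',b,c)$ is a progression. Applying (G2) to $(a,1,1)$ and $(a',b,c)$, and then (12), we get
$$G(a,b,c)-G(a',b,c)\le G(a,1,1)-G(a',1,1)<a-a'.$$
On the other hand, (G3) with $j=0$ and $l=a-a'$ says that
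$$G(a,b,c)\ge\min\{G(a,b+d,c),\ G(a',b,c)+a-a'-d\}.$$
For small $d>0$, the second term exceeds $G(a,b,c)$. By monotonicity, $G(a,b+d,c)=G(a,b,c)$ for all such $d$.

Thus the continuous function $b\mapsto G(a,b,c)$ is locally constant to the right at every point of $[c,(a+c)/2)$. It is therefore constant on $[c,(a+c)/2]$, which proves (14).

**Step 2.** *If $a$ and $a^+=a+4\varepsilon$ both lie in $Z$, with $\varepsilon>0$, then $\gamma\le40\varepsilon$.*

Define
$$D(c)=G(a,c,c),\qquad\psi(c)=G(a^+,c,c)-G(a,c,c).$$
By (G1), $D$ is nondecreasing and $2$-Lipschitz, and $0\le\psi\le4\varepsilon$. For $1\le c\le a-4\varepsilon$, put
$$c^+=c+4\varepsilon,\qquad b=\frac{a^++c}2=\frac{a+c^+}2\ \ge c^+ .$$
Identity (14) applies at each of the points $(a^+,b,c)$, $(a,b,c^+)$ and $(a^+,b,c^+)$. So (G2) gives
$$G(a,b,c)\le G(a^+,b,c)+G(a,b,c^+)-G(a^+,b,c^+)=D(c)+\psi(c)-\psi(c^+).$$

Next apply (G3) to the progression $(a,\frac{a+c}2,c)$, with $j=1$, $l=2\varepsilon$ and $d=\varepsilon$. Using monotonicity, and then the Lipschitz bound for $D$, we get
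$$G(a,b,c)\ge\min\{D(c+\varepsilon),\ D(c)+\varepsilon\}\ge D(c)+\tfrac12\big(D(c+\varepsilon)-D(c)\big).$$
Comparing the last two displays gives
$$D(c+\varepsilon)-D(c)\le2\big(\psi(c)-\psi(c+4\varepsilon)\big). \tag{15}$$

Let $c_k=1+k\varepsilon$, and let $m\ge0$ be the least integer with $c_m>a-4\varepsilon$. Then $c_m\le a$. Sum (15) over $c=c_0,\dots,c_{m-1}$. Both sides telescope, so
$$D(c_m)-D(1)\le2\sum_{k=0}^3\big(\psi(c_k)-\psi(c_{m+k})\big)\le32\varepsilon .$$
Also $D(a)-D(c_m)\le8\varepsilon$. By (13), $\gamma\le D(a)-D(1)\le40\varepsilon$, which proves Step 2.

Step 2 shows that distinct points of $Z$ are at least $\gamma/10$ apart. This is impossible for an infinite subset of $[1,2]$. Lemma 4 follows, and the proof of Theorem 1 is complete. ∎
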